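\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,esint,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title{Partial regularity for unsteady flows of power-law fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish a Caffarelli--Kohn--Nirenberg theorem for
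three-dimensional power-law fluids with exponent $p>9/5$, and partial
H\"older continuity of the velocity gradient. The proof combines an
$\cA$-Stokes approximation for shifted N-functions, modelled on the
$\cA$-harmonic approximation of Diening, Lengeler, Stroffolini and
Verde, with a Caccioppoli estimate for finite differences.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the interior regularity of solutions of
\begin{equation}\label{eq:pNS}
 \partial_t u+\Div(u\otimes u)-\Div S(Du)+\nabla\pi=0,\qquad \Div u=0
\end{equation}
in $U=\Omega\times(0,T)$, where $\Omega\subset\R^3$ is open and $Du$ is
the symmetric part of $\nabla u$. The model for the stress is the power
law $S(A)=(\mu+|A|)^{p-2}A$. For $p=2$ this is the Navier--Stokes system.

Weak solutions were constructed for $p\ge 11/5$ by Ladyzhenskaya and
Lions \cite{Lad,Lio}, for $p>8/5$ by Wolf \cite{Wol07} and for $p>6/5$
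in \cite{DRW}. In the periodic setting, strong solutions exist globally
if $p\ge11/5$ \cite{MNRR} and for a short time if $7/5<p\le2$
\cite{BDR}. For $p=2$, following work of Scheffer \cite{Sch},
Caffarelli, Kohn and Nirenberg \cite{CKN} proved that the singular set
of a suitable weak solution has vanishing one-dimensional parabolic
measure.

Much less is known about partial regularity for $p\ne2$. Guo and Zhu
\cite{GZ} treated stresses that contain a Newtonian part. Seregin
\cite{Ser1,Ser2} proved, under additional restrictions, partial
regularity with a singular set of dimension at most three. Related
systems without pressure are studied in \cite{AMS}. For the power law
itself, Wolf \cite{Wol09} described partial regularity and the estimate
of the singular set as an open problem and announced an approach by
rescaling; we know of no published proof. Breit \cite{Bre} proved an
$\cA$-Stokes approximation as a first step towards partial regularity of
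the gradient. He pointed out that the second step, a suitable
Caccioppoli inequality, is obstructed by the pressure. We address both
questions for all $p>9/5$.

Throughout, $p>9/5$, $\mu\in[0,1]$, $0<\nu\le L$, and
$S:\R^{3\times3}_{\rm sym}\to\R^{3\times3}_{\rm sym}$ satisfies:
\begin{enumerate}[label={\bf (H\arabic*)}]
\item $S$ is continuous, $S(0)=0$, and $S$ is $C^1$ on
 $\{A:\mu+|A|>0\}$;
\item $S'(A)B:B\ge\nu(\mu+|A|)^{p-2}|B|^2$ on this set, for all
 symmetric $B$;
\item $|S'(A)|\le L(\mu+|A|)^{p-2}$ on this set.
\end{enumerate}
We do not assume that $S$ is isotropic or has a potential. With
$p'=p/(p-1)$ we put
\[
 V(A)=(\mu+|A|)^{\frac{p-2}2}A,\qquad m=\min\{\tfrac32,p'\},\qquad
 s=\min\{2,p'\}.
\]
Under no-slip conditions the pressure is not known to be a function.
Following Wolf \cite{Wol07,Wol15}, we allow it to contain the time
derivative of a harmonic function.

\begin{definition}\label{def:suit}
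A solenoidal field $u$, locally of class
$L^\infty_tL^2_x\cap L^p_tW^{1,p}_x$ in $U$, is a \emph{suitable weak
solution} if there are $\pi\in L^m_{\rm loc}(U)$ and $a\in C(U;\R^3)$
with $\Div a=0$ and $\curl a=0$, such that $v=u+a$ satisfies, in the
sense of distributions,
\begin{gather}
 \partial_tv+\Div(u\otimes u)-\Div S(Du)+\nabla\pi=0,\label{eq:v}\\
 \partial_t\tfrac{|v|^2}2+\Div\Big(\tfrac{|v|^2}2u+\pi v-S(Du)v\Big)
 +S(Du):\nabla v\le v\cdot(u\cdot\nabla)a.\label{eq:LEI}
\end{gather}
\end{definition}

For $a=0$, \eqref{eq:LEI} is the usual local energy inequality. The
energy class embeds into $L^{5p/3}$, so $9/5$ is the threshold below
which the cubic term in \eqref{eq:LEI} need not be integrable.

\begin{definition}
A point of $U$ is \emph{strong} if $\nabla u\in L^\infty_tL^2_x$ and
$\nabla V(Du)\in L^2$ in a neighbourhood of it. A strong point is
\emph{regular} if, in a neighbourhood, $\nabla u$ is continuous in
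$(x,t)$ and H\"older continuous in $x$, uniformly in $t$. We write
$\Sigma_0$ for the set of points that are not strong and $\Sigma$ for
the set of points that are not regular.
\end{definition}

The sets $\Sigma_0\subset\Sigma$ are relatively closed. For $\sigma\ge1$
let $\cP^\beta_\sigma$ be the $\beta$-dimensional Hausdorff measure of
the metric $\max\{|x-x'|,|t-t'|^{1/\sigma}\}$, and let $\dim_\cP$ be the
dimension associated with $\sigma=2$. Thus $\dim_\cP U=5$.

\begin{theorem}[Main theorem]\label{thm:main}
Let $p>9/5$, let $S$ satisfy {\rm(H1)--(H3)}, and let $u$ be a suitable
weak solution.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $p\ge11/5$, then $\Sigma_0=\emptyset$. If $p<11/5$, then
\[
 \cP^{d_p}_\sigma(\Sigma_0)=0,\qquad\text{where}\quad
 \sigma=\frac2{3-p},\quad d_p=\frac{11-5p}{3-p}.
\]
\item If $\mu>0$, then $\dim_\cP\Sigma\le5-\min\{2,p'\}$. In particular,
 the regular points form an open set of full measure.
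\item If $\mu=0$, then almost every point at which $Du\neq0$ is regular.
\end{enumerate}
\end{theorem}

Part (a) is proved in Section~\ref{sec:strong}, and parts (b) and (c)
at the end of Section~\ref{sec:decay}. Suitable weak solutions exist by
Theorem~\ref{thm:exist}. Projecting $\Sigma_0$ onto the time axis and
noting that $d_p/\sigma=(11-5p)/2$, we obtain:

\begin{corollary}
Let $\Omega$ be any bounded open set and $u_0\in L^2_{\Div}(\Omega)$.
Then the no-slip problem for \eqref{eq:pNS} with initial value $u_0$ has
a weak solution with the properties {\rm(a)--(c)}. If $p<11/5$, the set
of times at which it has an interior point that is not strong is
$\mathcal H^{(11-5p)/2}$-null. If $p\ge11/5$, every weak solution has
the properties {\rm(a)--(c)}.
\end{corollary}

The exponents in (a) are those dictated by the scaling of the power law.
For the Navier--Stokes system a point is strong exactly when $u$ is
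bounded near it \cite{Serrin}, so (a) reduces to the theorem of
\cite{CKN}. For general $S$ we do not claim that $u$ is bounded near
every strong point, nor that the bound in (b) is optimal. If one can take
$a=0$, the proof gives H\"older continuity of $\nabla u$ in time as well.
In general this fails, as Serrin's Navier--Stokes flows
$u=\chi(t)\nabla\psi(x)$ with $\psi$ harmonic show.

Our treatment of the gradient rests on the idea of Diening, Lengeler,
Stroffolini and Verde \cite{DLSV}. They construct the approximating
function $h$ of an almost harmonic function $w$ directly, by solving a
linear problem. They estimate $w-h$ by duality, applying the Lipschitz
truncation to the test function, and obtain closeness of the gradients
in the modular of a shifted N-function, uniformly in the shift. This was
carried over to steady flows in \cite{BDF} and, with a loss in the
exponent, to unsteady flows in \cite{Bre}. In Theorem~\ref{thm:approx}
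we obtain closeness in the full energy, together with closeness of the
pressures. The point is to apply the energy estimate to $w-h$. There the
pressure is multiplied by a small function, so it only has to be bounded
by the excess. The inequality missing in \cite{Bre} is then not needed.

This argument applies near strong points. To find them we use the
balance of the kinetic energy below a given scale, which is familiar
from turbulence theory \cite{Ger,CET,DR}. For suitable solutions it
replaces testing with second differences, which is not permitted. We
combine it with an induction over scales on shrinking cylinders, in the
spirit of \cite{CKN,KP}.

\section{Notation and preliminary results}

The letters $c,C$ denote positive constants whose value may vary, and
$f\sim g$ means $c^{-1}f\le g\le cf$. For $z_0=(x_0,t_0)$ let
$Q_r(z_0)=B_r(x_0)\times(t_0-r^2,t_0+r^2)$, and let $Q_r=Q_r(0)$. In
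mixed spaces such as $L^\infty L^2$ the first factor refers to time. We
write $\|\cdot\|_\kappa$ for the $L^\kappa$-norm and $(g)_E$ for the mean
of $g$ over $E$. The symbol $\nabla$ always refers to $x$. Repeated
indices are summed, $(\Div G)_i=\partial_jG_{ij}$, and we often write $S$
and $V$ for $S(Du)$ and $V(Du)$.

On $\R^3$ we use the operators $\cN=\Delta^{-1}\Div$,
$\cK=\Delta^{-1}\Div\Div$ and $\PP=\Id-\nabla\cN$. For $1<\kappa<\infty$,
$\cK$ and $\PP$ are bounded on $L^\kappa(\R^3)$, and $\cN$ is bounded on
$L^\kappa(B)$ for every ball $B$, functions being extended by zero.

In Definition~\ref{def:suit} the field $a(t)$ is harmonic. Hence all
spatial derivatives of $a$ are continuous in $U$. Moreover $\nabla a$ is
symmetric, and
\begin{equation}\label{eq:press}
 \Delta\pi=\Div\Div(S-u\otimes u).
\end{equation}
A function of time may be added to $\pi$ without affecting
\eqref{eq:v} and \eqref{eq:LEI}.

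The shifted N-functions are
$\varphi_b(t)=\int_0^t(b+\tau)^{p-2}\tau\,d\tau\sim(b+t)^{p-2}t^2$ for
$b\ge0$. We put $\varphi=\varphi_1$. The following relations are
standard, see \cite{DE}.

\begin{lemma}\label{lem:hammer}
With constants depending only on $p,\nu,L$,
\begin{gather*}
 (S(A)-S(B)):(A-B)\sim|V(A)-V(B)|^2\sim\varphi_{\mu+|B|}(|A-B|),\\
 |S(A)-S(B)|\le c\,\varphi'_{\mu+|B|}(|A-B|).
\end{gather*}
\end{lemma}

Let $R\in[\frac12,1]$. On $B_R$ we use Korn's inequalities
\[
 \|w\|_{W^{1,\kappa}}\le c(\|Dw\|_\kappa+\|w\|_1),\qquad
 \|\nabla w-(\nabla w)_{B_R}\|_\kappa\le c\|Dw\|_\kappa
 \qquad(1<\kappa<\infty).
\]
On $Q_R$ we use the Gagliardo--Nirenberg inequalities
\begin{align}
 \|w\|_{5\kappa/3}&\le c\|w\|_{L^\infty L^2}^{2/5}
   \|w\|_{L^\kappa W^{1,\kappa}}^{3/5}\qquad(\kappa\ge\tfrac95),
   \label{eq:GN}\\
 \|w\|_{L^{9/4}L^{18/5}}&\le c\|w\|_{L^\infty L^2}^{1/5}
   \|w\|_{L^{9/5}W^{1,9/5}}^{4/5}.\label{eq:GN2}
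\end{align}
We denote by $\|\cdot\|_*$ the norm of $L^{9/5}L^{18/13}(Q_1)$, which is
dual to the left-hand side of \eqref{eq:GN2}.

\begin{lemma}[Lipschitz truncation \cite{AF,DMS}]\label{lem:lip}
Let $\psi\in C_0^\infty(B_1;\R^3)$ and $K>0$. There is
$\psi_K\in W^{1,\infty}_0(B_1;\R^3)$ with $|\nabla\psi_K|\le cK$ and
$\psi_K=\psi$ almost everywhere on $\{\cM(\nabla\psi)\le K\}$. Here $\cM$
is the Hardy--Littlewood maximal operator.
\end{lemma}

The function $\psi_K$ is given by an explicit extension formula, so it
depends measurably on parameters. The next lemma is the usual
consequence of Vitali's covering theorem, as in \cite{CKN}.

\begin{lemma}\label{lem:dens}
Let $g\in L^1_{\rm loc}(U)$, $\sigma\ge1$ and $0<\beta<3+\sigma$. For
$\cP^\beta_\sigma$-almost every $(x_0,t_0)\in U$,
\[
 \lim_{r\to0}r^{-\beta}\int_{t_0-r^\sigma}^{t_0+r^\sigma}
 \int_{B_r(x_0)}|g|\,dx\,dt=0.
\]
\end{lemma}

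\section{Suitable weak solutions}

In this section $\Omega$ is bounded. Let $L^2_{\Div}$ and
$W^{1,p}_{0,\Div}$ be the closures of the solenoidal fields of
$C_0^\infty(\Omega)$ in $L^2$ and $W^{1,p}$. A weak solution of the
no-slip problem is a field
$u\in C_w([0,T];L^2_{\Div})\cap L^p(0,T;W^{1,p}_{0,\Div})$ with
$u(0)=u_0$ that satisfies \eqref{eq:pNS} against solenoidal test
functions. The following proof uses Leray's regularization, and the
pressure decomposition and $L^\infty$-truncation as in \cite{Wol07}.

\begin{theorem}\label{thm:exist}
For every $u_0\in L^2_{\Div}$ the no-slip problem has a suitable weak
solution. If $p\ge11/5$, every weak solution is suitable.
\end{theorem}

\begin{proof}
Suppose that $u\in C_w([0,T];L^2_{\Div})$ satisfies $u(0)=u_0$ and
$\partial_tu=\Div G$ against solenoidal test functions, where
$G\in L^m(U)$. Put
\begin{equation}\label{eq:canon}
 \pi=\cK G,\qquad a(t)=u_0-u(t)+\int_0^t(\Div G-\nabla\pi)\,dt'.
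\end{equation}
Then $\Div a(t)=0$, and $a(t)$ annihilates solenoidal test functions, so
$\curl a(t)=0$. The map $t\mapsto a(t)$ is bounded and weakly continuous
in $W^{-1,m}$. By the mean value property $a\in C(U)$. Moreover,
$\partial_t(u+a)=\Div G-\nabla\pi$.

For a weak solution take $G=S-u\otimes u$. If $p\ge11/5$, then
$5p/6\ge p'$, so $G,\pi\in L^{p'}$. We may then test \eqref{eq:v} with
$\eta v$, $\eta\in C_0^\infty(U)$, and obtain \eqref{eq:LEI} with
equality.

For existence, replace $u\otimes u$ by $u_k\otimes b_k$, where $b_k$ is
the spatial mollification of $u_k$ at scale $1/k$. Then $b_k$ is bounded
and solenoidal, and $u_k\otimes b_k\in L^{p'}$. The Galerkin and
monotonicity method \cite{Lio} gives solutions $u_k$ that are bounded in
$L^\infty L^2\cap L^pW^{1,p}$. By the Aubin--Lions lemma, along a
subsequence, $u_k,b_k\to u$ in $L^\kappa(U)$ for all $\kappa<5p/3$.
We may also assume that $u_k(t)\rightharpoonup u(t)$ in $L^2$ for every
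$t$ and that $S_k:=S(Du_k)\rightharpoonup\bar S$ in $L^{p'}$.

Define $\pi_k,a_k$ and $\pi,a$ by \eqref{eq:canon} with
$G=S_k-u_k\otimes b_k$ and $G=\bar S-u\otimes u$, respectively. Then
$\pi_k\rightharpoonup\pi$ in $L^m$. For every $t$ we have
$a_k(t)\to a(t)$ locally uniformly with all derivatives, with bounds
independent of $t$. As above, $v_k=u_k+a_k$ satisfies \eqref{eq:LEI} with
equality, with $b_k$ as the transporting field.

Let $v=u+a$. The difference $w_k=v_k-v$ solves
$\partial_tw_k=\Div H_k+f_k$, where
\[
 H_k=S_k-\bar S-\cK(S_k-\bar S)\Id,\qquad
 f_k=\PP\big((u\cdot\nabla)u-(b_k\cdot\nabla)u_k\big).
\]
These are bounded in $L^{p'}$ and $L^{5p/8}$, respectively. Given
$\eps>0$, choose a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ near
$0$, $\chi=0$ on $[\eps,\infty)$ and $|t\chi'(t)|\le\eps$. Test with
$\eta\chi(|w_k|)w_k$, where $0\le\eta\in C_0^\infty(U)$. The terms
containing derivatives of $\eta$ tend to zero. Those containing $f_k$ or
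$\chi'$ are at most $C\eps$. Since $\Div w_k=0$, we get
\[
 \limsup_{k\to\infty}\iint\eta\,\chi(|w_k|)(S_k-\bar S):Dw_k\le C\eps.
\]
Now $\chi(|w_k|)\to1$ locally in measure, $\nabla a_k\to\nabla a$ in
$L^p_{\rm loc}$, and $Du_k\rightharpoonup Du$ in $L^p$. We may therefore
replace $Dw_k$ by $Du_k-Du$, and then $\bar S$ by $S(Du)$. As $\eps$ is
arbitrary, Lemma~\ref{lem:hammer} shows that $Du_k\to Du$ locally in
measure. Hence $\bar S=S(Du)$.

Finally we pass to the limit in the energy equality. We use Fatou's
lemma for $S_k:Du_k$. The other terms converge because $v_k\to v$ and
$b_k\to u$ in $L^{m'}_{\rm loc}$, where $m'=\max\{3,p\}<5p/3$.
\end{proof}

\section{Caccioppoli estimate}\label{sec:cacc}

Let $u$ be a suitable weak solution in $Q_1$ with
\begin{equation}\label{eq:M}
 \|u\|_{L^\infty L^2(Q_1)}+\|\nabla u\|_{L^p(Q_1)}+\|\pi\|_{L^m(Q_1)}
 +\sum_{k=0}^3\|\nabla^ka\|_{L^\infty(Q_1)}\le M.
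\end{equation}
In this section $C$ depends only on $p,\nu,L,M$; in particular it does
not depend on $\mu$. By \eqref{eq:GN}, $u$ and $v$ are bounded by $C$ in
$L^{5p/3}(Q_1)$, and hence in $L^3(Q_1)$. Let
$\tau_hg(x,t)=g(x+h,t)-g(x,t)$. For $R\ge\frac12$ and $R+\eps\le1$ define
\begin{align*}
 N(\eps,R)&=\eps^{-1}\sup_{|h|\le\eps}\|\tau_hv\|_{L^3(Q_R)},\\
 Y(\eps,R)&=\eps^{-2}\sup_{|h|\le\eps}\|\tau_hV\|^2_{L^2(Q_R)},\\
 X(\eps,R)&=Y(\eps,R)
   +\eps^{-2}\sup_{|h|\le\eps}\|\tau_hv\|^2_{L^\infty L^2(Q_R)}.
\end{align*}

\begin{lemma}\label{lem:diff}
Let $|h|\le\eps$ and $Y=Y(\eps,R)$. Then, on $Q_R$,
\[
 \|\tau_hv\|_p\le C\eps,\qquad
 \|\tau_hv\|_{L^pW^{1,p}}\le C\eps^{\min\{1,2/p\}}(1+Y^{1/2}).
\]
If $p\ge2$, then also $\|\tau_hS\|_{p'}\le C\eps Y^{1/2}$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:M}. Let
$g=\mu+|Du|+|Du(\cdot+h)|$, so that $\|g\|_p\le C$. If $p<2$,
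Lemma~\ref{lem:hammer} gives $|\tau_hDu|\le cg^{(2-p)/2}|\tau_hV|$. If
$p\ge2$, it gives $|\tau_hDu|^p\le c|\tau_hV|^2$ and
$|\tau_hS|\le cg^{(p-2)/2}|\tau_hV|$. The claims follow from the
inequalities of H\"older and Korn, since $|\tau_h\nabla a|\le C\eps$.
\end{proof}

Let $\rho(y)=\eps^{-3}\rho_1(y/\eps)$, where $\rho_1$ is a fixed radial
mollifier that is positive exactly on $B_{1/2}$. Put
$\av g(x)=\int\rho(y)g(x+y)\,dy$ and
\begin{equation}\label{eq:cov}
 [g,\tilde g]:=\av{g\tilde g}-\av g\av{\tilde g}
 =\frac12\iint\rho(y)\rho(y')\,
 (\tau_{y-y'}g\;\tau_{y-y'}\tilde g)(\cdot+y')\,dy\,dy'.
\end{equation}
For two vectors or two matrices the product is the scalar product.

\begin{lemma}\label{lem:sub}
Let $G=S-\pi\Id$, $f=(u\cdot\nabla)a$, $k=\frac12[v,v]$ and
\[
 J(x)=\frac12\int\rho(y)\,|v(x+y)-\av v(x)|^2\,u(x+y)\,dy.
\]
Then, in the sense of distributions on $B_{1-\eps}\times(-1,1)$,
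\begin{equation}\label{eq:sub}
 \partial_tk+\partial_j\big(J_j-[G_{ij},v_i]\big)+[S,Du]
 \le[f,v]-[v_i,u_j]\,\partial_j\av{v_i}-[S,\nabla a].
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{eq:v} reads
$\partial_tv_i+\partial_j(v_iu_j-G_{ij})=f_i$. Its mollification shows
that $\av v$ is smooth in $x$ and absolutely continuous in $t$. We
multiply the mollified equation by $\av v$ and use
$\av{v_iu_j}=[v_i,u_j]+\av{v_i}\av{u_j}$. This gives
\begin{multline*}
 \partial_t\tfrac12|\av v|^2+\partial_j\Big(\tfrac12|\av v|^2\av{u_j}
 +\av{v_i}[v_i,u_j]-\av{v_i}\av{G_{ij}}\Big)+\av S:\nabla\av v\\
 =\av f\cdot\av v+[v_i,u_j]\,\partial_j\av{v_i}.
\end{multline*}
Subtract this from the mollification of \eqref{eq:LEI}. The claim
follows from $[S,\nabla v]=[S,Du]+[S,\nabla a]$ and
\[
 J_j=\tfrac12\av{|v|^2u_j}-\tfrac12|\av v|^2\av{u_j}
 -\av{v_i}[v_i,u_j].\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:cacc}
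Let $\frac12\le R-d<R\le\frac9{10}$ and $0<\eps\le d/20$. Then
\[
 X(\eps/4,R-d)\le Cd^{-2}\big(1+N(\eps,R)^3+Y(\eps,R)^{1/2}\big).
\]
\end{theorem}

\begin{proof}
Write $N=N(\eps,R)$, $Y=Y(\eps,R)$ and
$Z=\eps^2d^{-2}(1+N^3+Y^{1/2})$. All times lie in $(-R^2,R^2)$, and $h$
denotes a vector with $|h|\le\eps$. Choose
$\eta\in C_0^\infty(Q_{R-d/2})$ with $0\le\eta\le1$, $\eta=1$ on
$Q_{R-3d/4}$ and
$|\nabla\eta|^2+|\nabla^2\eta|+|\partial_t\eta|\le cd^{-2}$. By
\eqref{eq:cov} and Lemma~\ref{lem:hammer}, $[S,Du]\ge c[V,V]$. Hence
\eqref{eq:sub} gives
\begin{equation}\label{eq:tested}
 \esssup_t\int\eta\,[v,v]\,dx+\iint\eta\,[V,V]\le c\,(I+II+III),
\end{equation}
where
\begin{gather*}
 I=\iint k|\partial_t\eta|+|J||\nabla\eta|+\eta\,|[f,v]|
   +\eta\,\big|[v_i,u_j]\partial_j\av{v_i}\big|,\\
 II=\int\Big|\int\eta\,[S,\nabla a]\,dx\Big|\,dt,\qquad
 III=\int\Big|\int[G_{ij},v_i]\,\partial_j\eta\,dx\Big|\,dt.
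\end{gather*}

\emph{Estimate of $I$.} On $Q_R$ we have
$\|\tau_hu\|_3+\|\tau_hf\|_3\le C\eps(1+N)$. By \eqref{eq:cov}, the
functions $k$, $[f,v]$ and $[v_i,u_j]$ are bounded by $C\eps^2(1+N)^2$ in
$L^{3/2}$ on the support of $\eta$. On this set Jensen's and H\"older's
inequalities give $\|J\|_1\le\eps^2N^2\|u\|_{L^3(Q_1)}$. From
$\partial_j\av v=-\int\partial_j\rho(y)\,\tau_yv\,dy$ we get
$\|\nabla\av v\|_3\le cN$ there. Thus $I\le CZ$.

\emph{Estimate of $II$.} We insert \eqref{eq:cov} and translate by $y'$.
It then suffices to bound $\int\tilde\eta\,\tau_hS:\tau_h\nabla a\,dx$ in
$L^1_t$, where $\tilde\eta=\eta(\cdot-y')$ and $|y'|\le\eps/2$. For
compactly supported $\psi$,
\begin{equation}\label{eq:parts}
 \Big|\int\tau_hg\;\psi\,dx\Big|=\Big|\int g\,\tau_{-h}\psi\,dx\Big|
 \le\eps\|g\|_{p'}\|\nabla\psi\|_p.
\end{equation}
With $g=S$ and $\psi=\tilde\eta\,\tau_h\nabla a$ we get
$II\le C\eps^2d^{-1}$.

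\emph{Estimate of $III$.} In the same way it suffices to bound
$\int\tau_hG:(\tau_hv\otimes\nabla\tilde\eta)\,dx$ in $L^1_t$. Only the
values of $G$ in $B_{R-2d/5}$ enter. Take
$\zeta\in C_0^\infty(B_{R-d/8})$ with $0\le\zeta\le1$, $\zeta=1$ on
$B_{R-d/4}$ and $|\nabla\zeta|\le c/d$. On $B_{R-d/4}$ write
$G=G_1+G_2+G_3$ with
\[
 G_1=\zeta S-\cK(\zeta S)\Id,\qquad G_2=\cK(\zeta u\otimes u)\Id.
\]
By \eqref{eq:press}, $G_3$ is harmonic in $B_{R-d/4}$, and
$\|G_3\|_m\le C$. Hence $\|\nabla G_3\|_m\le C/d$ over $B_{R-2d/5}$.
Since $m'\in\{3,p\}$, we have $\|\tau_hv\|_{m'}\le C\eps(1+N)$. So $G_3$
contributes at most $CZ$.

The operator $\cK$ commutes with $\tau_h$. Therefore
\[
 \|\tau_hG_2\|_{3/2}\le c\|\tau_h(\zeta u\otimes u)\|_{3/2}
 \le C\eps d^{-1}(1+N),
\]
and $G_2$ contributes at most $CZ$. If $p\ge2$, Lemma~\ref{lem:diff}
gives likewise $\|\tau_hG_1\|_{p'}\le C\eps(d^{-1}+Y^{1/2})$, which we
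pair with $\|\tau_hv\|_p\le C\eps$. If $p<2$, we use \eqref{eq:parts}
with $g=G_1$ and $\psi=\tau_hv\otimes\nabla\tilde\eta$. Here
$\|G_1\|_{p'}\le C$, and $\|\nabla\psi\|_p\le C\eps d^{-2}(1+Y^{1/2})$ by
Lemma~\ref{lem:diff}. In both cases $III\le CZ$.

\emph{The left-hand side.} Let $g$ be $v$ or $V$, and let $|t|<(R-d)^2$.
Since $\rho*\rho\ge c\eps^{-3}$ on $B_{\eps/2}$, \eqref{eq:cov} yields
\[
 \int\eta\,[g,g]\,dx\ge
 c\fint_{B_{\eps/2}}\int_{B_{R-d+\eps}}|\tau_yg|^2\,dx\,dy.
\]
For $|h|\le\eps/4$ write $\tau_hg=\tau_yg+(\tau_{h-y}g)(\cdot+y)$ and
average over $y\in B_{\eps/4}$. This shows that the last expression is at
least $c\int_{B_{R-d}}|\tau_hg|^2\,dx$. Now \eqref{eq:tested} gives the
claim.
\end{proof}

Conversely, $X$ controls the growth of $N$ from one scale to the next,
with the gain of a power of $\eps$.

\begin{lemma}\label{lem:gain}
Let $p<3$ and $\gamma=\frac16\min\{5p-9,3p-5\}>0$. Let $R,d,\eps$ be as
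in Theorem~\ref{thm:cacc}, with $R-2d\ge\frac12$. Then
\[
 N(\eps/4,R-2d)\le N(\eps,R)
 +C\eps^\gamma\big(1+X(\eps/4,R-d)^{1/2}\big).
\]
\end{lemma}

\begin{proof}
Let $|h|\le\eps/4$ and $w=\tau_hv$. Put $\beta=\min\{1,2/p\}$ and
$\Xi=1+X(\eps/4,R-d)^{1/2}$. On $Q_{R-d}$ we have
$\|w\|_{L^\infty L^2}\le\eps\Xi$ and, by Lemma~\ref{lem:diff},
$\|w\|_{L^pW^{1,p}}\le C\eps^\beta\Xi$. With \eqref{eq:GN} we obtain on
$Q_{R-2d}$, for $i=1,2,3$,
\[
 \|\tau_{ih}w\|_p\le C\eps^{1+\beta}\Xi,\qquad
 \|\tau_{ih}w\|_{5p/3}\le C\eps^{(2+3\beta)/5}\Xi.
\]
The number $\vartheta=(5p-9)/6\in(0,1)$ satisfies
\[
 \frac13=\frac\vartheta p+\frac{3(1-\vartheta)}{5p},\qquad
 \vartheta(1+\beta)+(1-\vartheta)\frac{2+3\beta}5=1+\gamma.
\]
Hence $\|\tau_{ih}w\|_3\le C\eps^{1+\gamma}\Xi$. It remains to take
$L^3$-norms in the identity
$4\tau_hv=\tau_{4h}v-\sum_{i=1}^3\tau_{ih}w$ and to divide by $\eps$.
\end{proof}

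\section{The set of strong points}\label{sec:strong}

We first draw two conclusions under the assumption \eqref{eq:M}.

\begin{lemma}\label{lem:L3}
If \eqref{eq:M} holds and $\nabla v\in L^3(Q_{4/5})$, then all points of
$Q_{1/2}$ are strong.
\end{lemma}

\begin{proof}
Here $C$ may depend on $\|\nabla v\|_{L^3(Q_{4/5})}$. Then
$N(\eps,R)\le C$ for $R\le\frac7{10}$ and $\eps\le\frac1{10}$. Given a
small $\eps>0$, put $d_i=2^{-i}/5$, $R_0=\frac12$, $R_i=R_{i-1}+d_i$ and
$x_i=1+X(4^i\eps,R_i)$. Let $n$ be the largest integer with
$8^n\eps\le1/100$. For $1\le i\le n$ we have $4^i\eps\le d_i/20$, so
Theorem~\ref{thm:cacc} gives $x_{i-1}\le C4^ix_i^{1/2}$. By
\eqref{eq:M}, $x_n\le C\eps^{-2}\le C64^n$. Therefore
\[
 x_0\le(C64^n)^{2^{-n}}\prod_{i=1}^n(C4^i)^{2^{1-i}}\le C
\]
uniformly in $\eps$. Letting $\eps\to0$ proves the claim.
\end{proof}

\begin{proposition}\label{pro:eps}
Let $p<3$. There is $\delta=\delta(p,\nu,L,M)>0$ with the following
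property. If \eqref{eq:M} holds and
$\|\nabla u\|_{L^p(Q_1)}+\|\nabla a\|_{L^\infty(Q_1)}\le\delta$, then all
points of $Q_{1/2}$ are strong.
\end{proposition}

\begin{proof}
Let $\eps_j=4^{-j}$, $d_j=j^{-2}$ and $R_j=\frac45+2\sum_{i\ge j}d_i$.
Put $N_j=N(\eps_j,R_j)$ and $Y_j=Y(\eps_j,R_j)$. With the constants of
Section~\ref{sec:cacc}, fix $j_0$ so that for all $j\ge j_0$
\[
 R_j\le\tfrac9{10},\quad\eps_j\le\tfrac{d_j}{20},\quad
 Cj^4(9+j^5)\le j^{10},\quad C\eps_j^\gamma(1+j^5)\le d_j.
\]
We show by induction that, for $j\ge j_0$,
\begin{equation}\label{eq:ind}
 N_j\le1+\sum_{j_0\le i<j}d_i\le2,\qquad Y_j\le j^{10}.
\end{equation}
We have $\|\tau_hv\|_p\le c\delta$, $\|\tau_hv\|_{5p/3}\le C$ and
$\|V\|_2^2\le c(\delta^2+\delta^p)$. Since $p<3<5p/3$, \eqref{eq:ind}
holds for $j=j_0$ if $\delta$ is small. Suppose it holds for $j$. By
Theorem~\ref{thm:cacc},
\[
 Y_{j+1}\le X(\eps_{j+1},R_j-d_j)\le Cj^4(9+j^5)\le j^{10}.
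\]
Lemma~\ref{lem:gain} then gives $N_{j+1}\le N_j+d_j$. This proves
\eqref{eq:ind}. It follows that $\nabla v\in L^3(Q_{4/5})$, and
Lemma~\ref{lem:L3} applies.
\end{proof}

Now let $u$ be a suitable weak solution in $U$ and let $z_0\in U$. For
$\sigma\ge1$ and small $r$ put
\begin{equation}\label{eq:scale}
 (u_r,a_r,v_r,\pi_r)(x,t)
 =(r^{\sigma-1}u,r^{\sigma-1}a,r^{\sigma-1}v,r^{2\sigma-2}\pi)
 (x_0+rx,t_0+r^\sigma t).
\end{equation}
This is a suitable weak solution for the stress
$S_r(A)=r^{2\sigma-2}S(r^{-\sigma}A)$. The latter satisfies (H1)--(H3)
with $\mu r^\sigma$ in place of $\mu$, and with $\nu,L$ multiplied by
$r^{\sigma(3-p)-2}$. For $\sigma=2/(3-p)$ this factor equals one, and
\begin{equation}\label{eq:scaleE}
 \iint_{Q_1}|\nabla u_r|^p
 =r^{-d_p}\int_{t_0-r^\sigma}^{t_0+r^\sigma}\int_{B_r(x_0)}|\nabla u|^p.
\end{equation}

\begin{proposition}\label{pro:limsup}
Let $p<3$ and $\sigma=2/(3-p)$. If $\|\nabla u_r\|_{L^p(Q_1)}\to0$ as
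$r\to0$, then $z_0$ is strong.
\end{proposition}

\begin{proof}
Here $m=3/2$ and $\sigma>5/3$. Norms are taken on $Q_1$, a bar denotes
the mean over $B_1$, and $o(1)$ refers to $r\to0$. All spatial
derivatives of $a_r$, including $a_r$ itself, tend to zero uniformly.
Also $\|S_r(Du_r)\|_{p'}\le c$ for small $r$. Put
\[
 \Pi(r)=\|\pi_r-\bar\pi_r\|_{3/2},\qquad
 W(r)=1+\|v_r\|_{L^\infty L^2}+\Pi(r).
\]
By Proposition~\ref{pro:eps} it suffices to show that $W$ is bounded
along a sequence $r_k\to0$. Poincar\'e's inequality and \eqref{eq:GN}
with $\kappa=9/5$ give
\begin{equation}\label{eq:osc}
 \|v_r-\bar v_r\|_1=o(1),\qquad
 \|v_r-\bar v_r\|_3+\|u_r-\bar u_r\|_3\le o(1)W(r)^{2/5}.
\end{equation}

Test \eqref{eq:LEI} with a cut-off function that equals one on
$B_{1/2}\times(-2^{-\sigma},2^{-\sigma})$. Since $\Div u_r=0$, we may
replace $|v_r|^2$ by $|v_r|^2-|\bar v_r|^2$ in the flux. By
\eqref{eq:osc} and $|\bar v_r|\le cW(r)$,
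\[
 \iint\big||v_r|^2-|\bar v_r|^2\big|\,|u_r|
 \le c\|v_r-\bar v_r\|_3^3+cW(r)^2\|v_r-\bar v_r\|_1\le o(1)W(r)^2.
\]
The right-hand side of \eqref{eq:LEI} also contributes $o(1)W(r)^2$. The
remaining terms are at most $c(1+\|v_r\|_3+\Pi(r))^2$. Together with
$\Pi(r/2)\le c\Pi(r)$ this gives
\begin{equation}\label{eq:W}
 W(r/2)\le c\big(1+\|v_r\|_3+\Pi(r)\big)+o(1)W(r).
\end{equation}

Fix $\theta\in(0,\frac12)$. Splitting $v_r=\bar v_r+(v_r-\bar v_r)$, we
find
\[
 \|v_{\theta r}\|_3\le c\theta^{\sigma-1}W(r)+o(1)W(r).
\]
In \eqref{eq:press} we may replace $u_r$ by $u_r-\bar u_r$. So in $B_1$
the function $\pi_r-\bar\pi_r$ is the sum of a harmonic function and
\[
 \cK\Big(\chi_{B_1}\big(S_r(Du_r)
 -(u_r-\bar u_r)\otimes(u_r-\bar u_r)\big)\Big).
\]
By \eqref{eq:osc}, the latter has $L^{3/2}$-norm at most $c+o(1)W(r)$. A
harmonic function $g$ satisfies
$\|g-(g)_{B_\theta}\|_{L^{3/2}(B_\theta)}\le
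c\theta^3\|g\|_{L^{3/2}(B_1)}$. After rescaling we get
\[
 \Pi(\theta r)\le c\theta^{4\sigma/3-1}W(r)+c_\theta+o(1)W(r).
\]
We insert these bounds into \eqref{eq:W} at the radius $\theta r$ and use
$W(\theta r)\le c_\theta W(r)$. The result is
\[
 W(\theta r/2)\le\big(c\theta^{2/3}+o(1)\big)W(r)+c_\theta,
\]
with $c$ independent of $\theta$. Choose $\theta$ with
$c\theta^{2/3}\le\frac14$. Then $W(\theta r/2)\le\frac12W(r)+c_\theta$
for all small $r$, and iteration gives the required sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(a)}]
If $p<11/5$, combine Proposition~\ref{pro:limsup}, \eqref{eq:scaleE} and
Lemma~\ref{lem:dens}. If $11/5\le p<3$, then $d_p\le0$, so
\eqref{eq:scaleE} tends to zero at every point. If $p\ge3$, use
\eqref{eq:scale} with $\sigma=1$ and one small $r$, and apply
Lemma~\ref{lem:L3}.
\end{proof}

\section{The $\cA$-Stokes approximation}

From now on we fix an exponent $q$ with $1<q<\min\{\frac43,p'\}$. For a
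velocity $w$ and a pressure $\varpi$ on $Q_r$ we define
\[
 \Phi_r(w,\varpi)=\esssup_{|t|<r^2}\fint_{B_r}\frac{|w|^2}{r^2}\,dx
 +\fint_{Q_r}\varphi(|Dw|)+\Big(\fint_{Q_r}|\varpi|^q\Big)^{2/q}.
\]
Let $\bar p=\min\{p,2\}$, $R\in[\frac12,1]$ and $\lambda\le1$. If
$\Phi_R(w,0)\le c\lambda^2$, then splitting at $|Dw|=1$ and using Korn's
inequality we get, on $Q_R$,
\begin{equation}\label{eq:korn}
 \|w\|_{L^{\bar p}W^{1,\bar p}}\le c\lambda,\qquad
 \|w\|_{L^pW^{1,p}}\le c\lambda^{2/p}\quad\text{if }p\ge2.
\end{equation}
Let $\cA$ be a linear map of $\R^{3\times3}_{\rm sym}$ into itself with
\begin{equation}\label{eq:ell}
 \cA B:B\ge\Lambda^{-1}|B|^2,\qquad|\cA|\le\Lambda.
\end{equation}
We call $(h,\varpi_h)$ an \emph{$\cA$-Stokes flow} if
$\partial_th-\Div\cA Dh+\nabla\varpi_h=0$ and $\Div h=0$. In this section
$c$ depends only on $p,q,\Lambda$. The following theorem is our
counterpart of the approximation theorem of \cite{DLSV}.

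\begin{theorem}\label{thm:approx}
For every $\eps>0$ there is $\delta=\delta(p,q,\Lambda,\eps)>0$ with the
following property. Let $0<\lambda\le1$, let
$\Phi_1(w,\varpi)\le\lambda^2$, and let
\begin{equation}\label{eq:w}
 \partial_tw-\Div H+\nabla\varpi=F,\qquad\Div w=0\qquad\text{in }Q_1,
\end{equation}
where the symmetric tensor field $H$ satisfies
\begin{equation}\label{eq:H}
 H:Dw\ge\Lambda^{-1}\varphi(|Dw|),\qquad|H|\le\Lambda\varphi'(|Dw|).
\end{equation}
Assume that $(w,\varpi)$ is \emph{almost an $\cA$-Stokes flow}, that is,
\begin{equation}\label{eq:almost}
 \|F\|_*\le\delta\lambda,\qquad
 \Big|\iint_{Q_1}(H-\cA Dw):\nabla\psi\Big|
 \le\delta\lambda\|\nabla\psi\|_\infty
\end{equation}
for all $\psi$ with $\nabla\psi\in L^\infty(Q_1)$ that vanish on the
lateral boundary. Then there is an $\cA$-Stokes flow $(h,\varpi_h)$ in
$Q_1$ with
\begin{gather}
 \sum_{k=0}^2\Big(\|\nabla^kh\|_\infty
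 +\|\partial_t\nabla^kh\|_{L^qL^\infty}
 +\|\nabla^k\varpi_h\|_{L^qL^\infty}\Big)\le c\lambda
 \quad\text{on }Q_{3/4},\label{eq:hreg}\\
 \Phi_{1/2}(w-h,\varpi-\varpi_h)\le\eps\lambda^2.\label{eq:close}
\end{gather}
\end{theorem}

It is essential that $\delta$ does not depend on $\lambda$. Since
$\varphi(\lambda t)=\lambda^p\varphi_{1/\lambda}(t)$, this is uniformity
in the shift for the function $w/\lambda$. Before the proof we record two
standard facts of the linear theory; compare \cite{Bre}.

\begin{lemma}\label{lem:lin}
Let $k\in\{-1,0\}$ and $g\in L^q(-1,1;W^{k,q}(\R^3))$. There is a unique
solenoidal $e\in L^qW^{k+2,q}\cap W^{1,q}W^{k,q}$ with
\[
 \partial_te-\PP\Div\cA De=\PP g,\qquad e(-1)=0.
\]
Its norm is at most $c\|g\|_{L^qW^{k,q}}$.
\end{lemma}

\begin{proof}
Let $\mathcal L(\xi)$ be the symbol of
$-\PP\Div\cA D\PP-\Delta(\Id-\PP)$. It is smooth for $\xi\ne0$ and
homogeneous of degree two, and
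$\operatorname{Re}\mathcal L(\xi)y\cdot\bar y\ge c^{-1}|\xi|^2|y|^2$.
Hence $|(1+i\xi_0+\mathcal L(\xi))^{-1}|\le c(1+|\xi_0|+|\xi|^2)^{-1}$.
It follows that
$\mathfrak m=(1+|\xi|^2)(1+i\xi_0+\mathcal L(\xi))^{-1}$ satisfies
\[
 |\xi_0|^j|\xi|^l\,|\partial_{\xi_0}^j\nabla_\xi^l\mathfrak m|\le c_{j,l}.
\]
By the Marcinkiewicz theorem, $\mathfrak m$ is a multiplier on
$L^q(\R^4)$. For smooth compactly supported $g$, define $e$ by Duhamel's
formula. Then $(1-\Delta)\exp(-t)e$ is obtained from $\exp(-t)\PP g$ by
applying $\mathfrak m$, which gives the estimate. Existence follows by
density. Uniqueness follows from the solvability of the adjoint problem
with exponent $q'$, which is proved in the same way.
\end{proof}

\begin{lemma}\label{lem:int}
An $\cA$-Stokes flow with
$\|h\|_{L^qW^{1,q}(Q_1)}+\|\varpi_h\|_{L^q(Q_1)}\le\lambda$ satisfies
\eqref{eq:hreg}.
\end{lemma}

\begin{proof}
For $\eta\in C_0^\infty(Q_1)$ the function
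$\partial_t(\eta h)-\Div\cA D(\eta h)+\nabla(\eta\varpi_h)$ is bounded by
$c_\eta\lambda$ in $L^q$. We have
$\eta h=\PP(\eta h)+\nabla\Delta^{-1}(h\cdot\nabla\eta)$, and the second
derivatives of the last term obey the same bound. So $\PP(\eta h)$ solves
the problem of Lemma~\ref{lem:lin} with a datum in $L^q$. Uniqueness for
$k=-1$ and existence for $k=0$ give
$\|\nabla^2(\eta h)\|_q\le c_\eta\lambda$. The equation
$\Delta\varpi_h=\Div\Div\cA Dh$ then gives a local $L^q$-bound for
$\nabla\varpi_h$.

Repeating this for spatial derivatives, we bound all $\nabla^kh$ and
$\nabla^k\varpi_h$ locally in $L^q$. The equation then bounds all
$\partial_t\nabla^kh$. Sobolev's embedding, first in $x$ and then in $t$,
completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Let $\delta\le1$. We write $o(1)$ for quantities that depend only on
$p,q,\Lambda,\delta$, are bounded by $c$, and tend to zero with $\delta$.

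\emph{Step 1: duality and truncation.} Let $H_1$ and $H_2$ be the parts
of $H$ on $\{|Dw|\le1\}$ and $\{|Dw|>1\}$. By \eqref{eq:H}, $H\in L^{p'}$
and
\begin{equation}\label{eq:split}
 \|H_1\|_2\le c\lambda,\qquad\|H_2\|_s\le c\lambda^{2/s}\le c\lambda.
\end{equation}
So $G=H-\cA Dw$ satisfies $\|G\|_{q_1}\le c\lambda$, where
$q_1=\min\{p,p'\}>q$. Let $\psi\in C_0^\infty(Q_1)$ with
$\|\nabla\psi\|_{q'}\le1$, and apply Lemma~\ref{lem:lip} at each time.
Since $q_1'<q'$,
\[
 \|\nabla(\psi-\psi_K)\|_{q_1'}^{q_1'}
 \le c\iint_{\{\cM(\nabla\psi)>K\}}\cM(\nabla\psi)^{q_1'}
 \le cK^{q_1'-q'}.
\]
Using \eqref{eq:almost} for $\psi_K$ with $K=\delta^{-1/2}$, we get
\[
 \Big|\iint G:\nabla\psi\Big|\le c\lambda\big(\delta K+K^{1-q'/q_1'}\big)
 =o(1)\lambda.
\]
By the Hahn--Banach theorem there is $\tilde G\in L^q(Q_1)$ with
$\Div\tilde G=\Div G$ in $Q_1$ and $\|\tilde G\|_q\le o(1)\lambda$.

\emph{Step 2: construction of $h$.} Extend $\tilde G$ and $F$ by zero.
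Let $e$ be given by Lemma~\ref{lem:lin} with $g=\Div\tilde G+F$, and put
$\varpi_e=\cK(\cA De+\tilde G)+\cN F$. Then
$\partial_te-\Div\cA De+\nabla\varpi_e=\Div\tilde G+F$. As
$\|F\|_q\le c\|F\|_*$,
\begin{equation}\label{eq:weak}
 \|e\|_{L^qW^{1,q}(Q_1)}+\|\varpi_e\|_{L^q(Q_1)}\le o(1)\lambda.
\end{equation}
The pair $(h,\varpi_h)=(w-e,\varpi-\varpi_e)$ is an $\cA$-Stokes flow in
$Q_1$. It satisfies \eqref{eq:hreg} by \eqref{eq:korn}, \eqref{eq:weak}
and Lemma~\ref{lem:int}.

In particular $\Phi_{3/4}(e,0)\le c\lambda^2$, so \eqref{eq:korn} applies
to $e$. From now on norms are taken on $Q_{3/4}$. By \eqref{eq:GN},
$\|e\|_{5\bar p/3}\le c\lambda$, and $\|e\|_{5p/3}\le c\lambda^{2/p}$ if
$p\ge2$. We interpolate these bounds and
$\|e\|_{L^\infty L^2}\le c\lambda$ with \eqref{eq:weak}. Recalling that
$s'=\max\{2,p\}$, and using also \eqref{eq:GN2}, we obtain
\begin{equation}\label{eq:esmall}
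\begin{aligned}
 \|e\|_2+\|e\|_{L^{q'}L^1}&\le o(1)\lambda,\qquad
 \|e\|_{s'}\le o(1)\lambda^{2/s'},\\
 \|e\|_{L^{9/4}L^{18/5}}&\le c\lambda.
\end{aligned}
\end{equation}

\emph{Step 3: the energy of $e$.} With $\hat H=H-\cA Dh$ we have
\[
 \partial_te-\Div\hat H+\nabla\varpi_e=F.
\]
Let $\chi$ be the indicator function of $B_{3/4}$. Taking the divergence
shows that
\[
 \varpi_e=\cK(\chi\hat H)+\cN(\chi F)+\varpi_0
\]
with $\varpi_0$ harmonic in $B_{3/4}$. Both $\hat H$ and
$\cK(\chi\hat H)$ belong to $L^{p'}$ and split as in \eqref{eq:split}.
Further, $\|\cN(\chi F)\|_*\le c\delta\lambda$. Hence
$\|\varpi_0\|_q\le c\lambda$, so $\varpi_0$ and $\nabla\varpi_0$ are
bounded by $c\lambda$ in $L^qL^\infty(Q_{2/3})$.

Thus on $Q_{2/3}$
\[
 \partial_te\in L^{p'}W^{-1,p'}+L^{9/5}L^{18/13}+L^1L^2,\qquad
 e\in L^pW^{1,p}\cap L^{9/4}L^{18/5}\cap L^\infty L^2.
\]
We may therefore test with $\eta e$, where
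$0\le\eta\in C_0^\infty(Q_{2/3})$ and $\eta=1$ on $Q_{1/2}$. By
\eqref{eq:esmall}, for almost every $t$,
\begin{equation}\label{eq:energy}
\begin{aligned}
 \frac12\int\eta|e(t)|^2+\int_{-1}^t\!\int\eta\,\hat H:De
 &\le c\iint_{Q_{2/3}}\big(|e|+|\hat H|+|\varpi_e|+|F|\big)|e|\\
 &\le o(1)\lambda^2.
\end{aligned}
\end{equation}

We claim that on $Q_{3/4}$
\begin{equation}\label{eq:point}
 \hat H:De\ge c^{-1}\varphi(|De|)-c\lambda|De|.
\end{equation}
Since $|Dh|\le c\lambda$, it suffices to prove this for $H$ in place of
$\hat H$. Let $K_0$ be large, depending on $p,q,\Lambda$. Where
$|Dw|\ge K_0\lambda$, \eqref{eq:H} gives
$|H||Dh|\le(2\Lambda)^{-1}\varphi(|Dw|)$, and $|De|\le2|Dw|$. Hence
$H:De\ge c^{-1}\varphi(|De|)$ there. Elsewhere $|H|+|De|\le c\lambda$, so
$\varphi(|De|)+|H||De|\le c\lambda|De|$. This proves \eqref{eq:point}.

By \eqref{eq:weak}, $\lambda\|De\|_1\le o(1)\lambda^2$. So
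\eqref{eq:energy}, \eqref{eq:point} and \eqref{eq:weak} give
$\Phi_{1/2}(e,\varpi_e)\le o(1)\lambda^2$, which is \eqref{eq:close} for
small $\delta$.
\end{proof}

\section{Almost $\cA$-Stokes flows}\label{sec:almost}

We return to a suitable weak solution $u$. Near a strong point the
inequality \eqref{eq:LEI} is no longer needed, and we can choose a more
convenient pressure.

\begin{lemma}\label{lem:pressure}
Every strong point has a cylindrical neighbourhood $Q^*$ of strong points
with $u\in L^\infty L^6(Q^*)$ and the following property. Near
$\overline{Q^*}$, equation \eqref{eq:v} holds for a pair $(\pi,a)$ with
$a$ as in Definition~\ref{def:suit} and
\[
 \pi\in L^{p'}+L^2W^{1,2}\subset L^s.
\]
If $\mu>0$, then also $\nabla\pi,\partial_tv\in L^s(Q^*)$ and
$|\nabla^2u|\le C(1+|Du|)^{1/2}|\nabla V|$.
\end{lemma}

\begin{proof}
All statements are local. By Sobolev's embedding $u\in L^\infty L^6$ and
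$V\in L^2L^6$. Korn's inequality gives $\nabla u\in L^pL^{3p}$. Together
with $\nabla u\in L^\infty L^2$ this yields
$\nabla u\in L^{p+4/3}\subset L^3$. Hence $(u\cdot\nabla)u\in L^2$.

With a spatial cut-off function $\zeta$ put
$\tilde\pi=\cK(\zeta S)-\cN(\zeta(u\cdot\nabla)u)$. Then
$\pi-\tilde\pi\in L^m$ is harmonic on a ball where $\zeta=1$. We replace
$(\pi,a)$ by
\[
 \Big(\tilde\pi,\;a+\int_{t_0}^t\nabla(\pi-\tilde\pi)\,dt'\Big).
\]
If $\mu>0$, the map $V$ is a $C^1$-diffeomorphism, and the chain rule
gives
\[
 |\nabla Du|\le C(1+|Du|)^{\frac{2-p}2}|\nabla V|,\qquad
 |\nabla S|\le C(1+|Du|)^{\frac{p-2}2}|\nabla V|.
\]
So $\nabla S\in L^s$, hence $\nabla\tilde\pi\in L^s$, and
$\partial_tv\in L^s$ by \eqref{eq:v}. Finally,
$|\nabla^2u|\le c|\nabla Du|$ holds for every vector field.
\end{proof}

The term added to $a$ and its spatial derivatives are H\"older continuous
in time. This accounts for the remark on $a=0$ in the introduction.

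We fix $Q^*$, $\pi$, $a$ and $v=u+a$ as in the lemma. From now on
constants may depend on $\|u\|_{L^\infty L^6(Q^*)}$, on $a$ and on $S$.

An \emph{affine flow with gradient $P$} is a pair
\[
 \ell(x,t)=b(t)+Px,\qquad\pi_\ell(x,t)=b_0(t)-b'(t)\cdot x,
\]
where $P$ is a constant trace-free matrix, $b\in W^{1,q}$ and
$b_0\in L^q$. Thus $\partial_t\ell+\nabla\pi_\ell=0$. Affine flows form a
vector space that is invariant under translations and parabolic
rescaling. Polynomials with time-dependent coefficients are used for a
similar purpose in \cite{DLW}. Given $Q_r(z_0)\subset Q^*$ and an affine
flow, put
\begin{equation}\label{eq:blow}
 (w,\varpi)(x,t)=\Big(\frac{v-\ell}r,\;\pi-\pi_\ell\Big)
 (x_0+rx,t_0+r^2t).
\end{equation}
The \emph{excess} $E(z_0,r,P)$ is the infimum of $\Phi_1(w,\varpi)$ over
all affine flows with gradient $P$. For $M\ge1$ we call $(z_0,P)$
\emph{$M$-admissible} if
\[
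 |P|\le M,\qquad\mu+|A_0|\ge1/M,\qquad\text{where }
 A_0=P^{\rm sym}-\nabla a(z_0).
\]

\begin{lemma}\label{lem:almost}
For every $M$ there are $\Lambda,C,r_0>0$ such that the following holds
whenever $(z_0,P)$ is $M$-admissible, $r\le r_0$ and
$Q_r(z_0)\subset Q^*$.
\begin{enumerate}[label={\rm(\roman*)}]
\item The map $\cA=S'(A_0)$ satisfies \eqref{eq:ell}. The pair
 \eqref{eq:blow} satisfies \eqref{eq:w} and \eqref{eq:H}, with
 $\|F\|_*\le Cr^{1/2}(1+\|\nabla w\|_{9/5})$.
\item For every $\delta>0$ there is $\lambda_0\in(0,1]$, independent of
 $z_0$, $r$ and the affine flow, such that
 $\Phi_1(w,\varpi)\le\lambda^2$ and $r^{1/4}\le\lambda\le\lambda_0$ imply
 \eqref{eq:almost}.
\end{enumerate}
\end{lemma}

\begin{proof}
Below, $u$, $\nabla u$ and $\nabla a$ are evaluated at
$(x_0+rx,t_0+r^2t)$. Let $A=P^{\rm sym}-\nabla a$, so that $Du=A+Dw$.
Then \eqref{eq:w} holds with
\[
 H=S(A+Dw)-S(A),\qquad F=\Div S(A)-r(u\cdot\nabla)u.
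\]
By uniform continuity of $\nabla a$, $\|A-A_0\|_\infty\to0$ as $r\to0$,
uniformly in $z_0$. So $1/(2M)\le\mu+|A|\le C$ for small $r$, and
Lemma~\ref{lem:hammer} gives \eqref{eq:H}. The bounds \eqref{eq:ell}
follow from (H2) and (H3). Moreover,
\[
 |\Div S(A)|\le Cr,\qquad\|ru\|_{L^\infty L^6(Q_1)}\le Cr^{1/2},\qquad
 |\nabla u|\le C+|\nabla w|.
\]
Since $\frac16+\frac59=\frac{13}{18}$, this proves (i).

Under the assumptions of (ii), $\|F\|_*\le C\lambda^2$ by (i) and
\eqref{eq:korn}. Let $\omega$ be a modulus of continuity of $S'$ on the
compact set $\{B:1/(4M)\le\mu+|B|\le C+1\}$, and let $0<\kappa\le1/(4M)$.
Then
\[
 |H-\cA Dw|\le
 \begin{cases}
 \omega(\kappa+\|A-A_0\|_\infty)\,|Dw|&\text{if }|Dw|\le\kappa,\\
 C_\kappa\,\varphi(|Dw|)&\text{if }|Dw|>\kappa.
 \end{cases}
\]
Therefore
\[
 \|H-\cA Dw\|_1\le c\,\omega(\kappa+\|A-A_0\|_\infty)\,\lambda
 +C_\kappa\lambda^2.
\]
As $r\le\lambda_0^4$, we obtain \eqref{eq:almost} by choosing first
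$\kappa$ and then $\lambda_0$ small.
\end{proof}

\section{Excess decay estimate}\label{sec:decay}

We keep the setting of Section~\ref{sec:almost} and put
$\alpha=1-1/q\in(0,\frac14)$.

\begin{proposition}\label{pro:decay}
For every $M$ there are $\theta\in(0,\frac12)$, $\lambda_0\in(0,1]$ and
$c_1$ with the following property. Let $(z_0,P)$ be $M$-admissible,
$Q_r(z_0)\subset Q^*$, and
\[
 E(z_0,r,P)<\lambda^2,\qquad r^{1/4}\le\lambda\le\lambda_0.
\]
Then there is a trace-free $P'$ with $|P'-P|\le c_1\lambda$ and
$E(z_0,\theta r,P')<\theta^{2\alpha}\lambda^2$.
\end{proposition}

\begin{proof}
Choose an affine flow with $\Phi_1(w,\varpi)\le\lambda^2$, and let
$\eps>0$. If $\lambda_0$ is small, Lemma~\ref{lem:almost} and
Theorem~\ref{thm:approx} provide $(h,\varpi_h)$ with \eqref{eq:hreg} and
\eqref{eq:close}. Consider the affine flow
\[
 \ell_1=h(0,t)+\nabla h(0,0)x,\qquad
 \pi_1=\varpi_h(0,t)-\partial_th(0,t)\cdot x.
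\]
By \eqref{eq:hreg} and H\"older's inequality in time, on $Q_\theta$
\[
 \theta^{-1}|h-\ell_1|+|\nabla h-\nabla\ell_1|
 \le c\lambda(\theta+\theta^{2-2/q})\le c\lambda\theta^{2\alpha}.
\]
Since $\partial_th=\Div\cA Dh-\nabla\varpi_h$, Taylor's formula gives on
$Q_\theta$
\[
 |\varpi_h-\pi_1|\le
 c\theta^2\|\nabla^2\varpi_h(t)\|_{L^\infty(B_{3/4})}+c\lambda\theta.
\]
The $L^q$-mean of the right-hand side over $Q_\theta$ is at most
$c\lambda\theta^{2\alpha}$. Together with \eqref{eq:close} we get
\[
 \Phi_\theta(w-\ell_1,\varpi-\pi_1)
 \le c\big(\theta^{4\alpha}+\eps\theta^{-10}\big)\lambda^2,
\]
where $c$ is independent of $\theta$ and $\eps$. The left-hand side is an
upper bound for $E(z_0,\theta r,P')$ with $P'=P+\nabla h(0,0)$. It
remains to choose first $\theta$ and then $\eps$ small.
\end{proof}

\begin{proposition}[Regularity criterion]\label{pro:crit}
Let $z_0\in Q^*$, and let $P$ be a matrix with
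$\mu+|P^{\rm sym}-\nabla a(z_0)|>0$ and
\begin{equation}\label{eq:crit}
 \lim_{r\to0}\fint_{Q_r(z_0)}
 \Big(|\nabla v-P|^p+|\pi-(\pi)_{B_r(x_0)}(t)|^s\Big)=0.
\end{equation}
Then $\nabla v$ is $\alpha$-H\"older continuous near $z_0$ for the
parabolic metric. In particular, $z_0$ is regular.
\end{proposition}

\begin{proof}
By \eqref{eq:crit}, $P$ is trace-free. We first show that the excess
tends to zero. Fix $0\le\zeta\in C_0^\infty(B_1)$ with $\int\zeta=1$. In
\eqref{eq:blow} take $\pi_\ell=(\pi)_{B_r(x_0)}(t)$ and $\ell=b+Px$,
where the constant $b$ is such that $\iint_{Q_1}w\zeta=0$. By
\eqref{eq:crit} and Lemma~\ref{lem:almost}(i),
\[
 \|\nabla w\|_p+\|H\|_{p'}+\|\varpi\|_s+\|F\|_*\to0\qquad(r\to0).
\]
Testing \eqref{eq:w} with $\zeta$ shows that $\int w(t)\zeta\,dx\to0$
uniformly in $t$. Hence $\|w\|_{L^pW^{1,p}}\to0$.

Now test with $\eta^2w$, where $\eta\in C_0^\infty(Q_1)$ equals one on
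$Q_{1/2}$. This is permitted because $\varpi\in L^{p'}+L^2W^{1,2}$. As
$H:Dw\ge0$, the number $y=\|\eta w\|_{L^\infty L^2}$ satisfies
\[
 y^2\le cy\|w\|_{L^1L^2}+c(\|H\|_s+\|\varpi\|_s)\|\eta w\|_{s'}
 +c\|F\|_*\|\eta w\|_{L^{9/4}L^{18/5}}.
\]
The last two norms of $\eta w$ are at most $c(y+\|w\|_{L^pW^{1,p}})$. So
$y^2\le o(1)(1+y)$, and $y\to0$. Thus $E(z_0,r/2,P)\to0$.

Choose $M\ge|P|+1$ with $\mu+|P^{\rm sym}-\nabla a(z_0)|\ge3/M$. With the
constants of Proposition~\ref{pro:decay}, fix $\lambda\le\lambda_0$ such
that $c_1\lambda/(1-\theta^\alpha)\le1/M$. For $z\in Q_r(z_0)$ we have
$E(z,r,P)\le cE(z_0,2r,P)$. We can therefore fix $r\le\lambda^4$ such
that $Q_{2r}(z_0)\subset Q^*$ and, for all $z\in Q_r(z_0)$,
\[
 E(z,r,P)<\lambda^2,\qquad|\nabla a(z)-\nabla a(z_0)|\le1/M.
\]
Let $r_k=\theta^kr$ and $\lambda_k=\theta^{\alpha k}\lambda$. Then
$r_k^{1/4}\le\lambda_k$, because $\alpha<\frac14$. By induction,
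Proposition~\ref{pro:decay} yields matrices $P_k=P_k(z)$ with $P_0=P$ and
\[
 E(z,r_k,P_k)<\lambda_k^2,\qquad|P_{k+1}-P_k|\le c_1\lambda_k.
\]
Indeed $|P_k-P|\le1/M$, so $(z,P_k)$ remains $M$-admissible. By
\eqref{eq:korn},
\[
 \fint_{Q_{r_k}(z)}|\nabla v-P_k|\le c\theta^{\alpha k}\lambda
 \qquad\text{for all }k\ge0\text{ and }z\in Q_r(z_0).
\]
Campanato's theorem for the parabolic metric gives the H\"older
continuity of $\nabla v$. Since $\nabla u=\nabla v-\nabla a$, the point
$z_0$ is regular.
\end{proof}

It remains to estimate the set on which \eqref{eq:crit} fails.

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(b)} and {\rm(c)}]
Suppose first that $p<11/5$. A cylinder of radius $r\le1$ and height
$2r^\sigma$ is covered by $cr^{-(2-\sigma)_+}$ parabolic cylinders of
radius $r$. So part (a) gives
$\dim_\cP\Sigma_0\le d_p+(2-\sigma)_+<2$. For $p\ge11/5$ the set
$\Sigma_0$ is empty. The complement of $\Sigma_0$ is covered by countably
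many cylinders $Q^*$, and it suffices to work in one of them.

Almost every $z_0\in Q^*$ is a Lebesgue point of $\nabla v\in L^p$ and
$\pi\in L^s$ with respect to parabolic cylinders. At such a point
\eqref{eq:crit} holds with $P=\nabla v(z_0)$, and
$P^{\rm sym}-\nabla a(z_0)=Du(z_0)$. This proves (c).

Now let $\mu>0$ and $0<\beta<1$. By Lemmas~\ref{lem:pressure}
and~\ref{lem:dens}, for $\cP_2^{5-s+\beta}$-almost every $z_0\in Q^*$ and
all small $r$,
\begin{equation}\label{eq:good}
 r^s\fint_{Q_r(z_0)}
 \big(|\nabla V|^2+|\nabla\pi|^s+|\partial_tv|^s\big)\le r^\beta.
\end{equation}
We show that \eqref{eq:crit} holds at every such point; then (b) follows
from Proposition~\ref{pro:crit} by letting $\beta\to0$. We may take
$z_0=0$. The condition on $\pi$ follows from \eqref{eq:good} and
Poincar\'e's inequality.

With $\zeta$ as in the previous proof, let $\zeta_r=r^{-3}\zeta(\cdot/r)$
and $P_r(t)=\int\nabla v(t)\,\zeta_r\,dx$. Integration by parts gives,
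for $|t|,|t'|<r^2$,
\begin{equation}\label{eq:time}
 |P_r(t)-P_r(t')|\le cr\fint_{Q_r}|\partial_tv|\le cr^{\beta/2}.
\end{equation}
We combine this with Poincar\'e's inequality at each time, the bound for
$\nabla^2u$ in Lemma~\ref{lem:pressure}, and \eqref{eq:good}. This gives
\[
 \fint_{Q_r}|\nabla v-(\nabla v)_{Q_r}|
 \le cr\fint_{Q_r}|\nabla^2v|+cr^{\beta/2}
 \le Cr^{\beta/2}\Big(1+\fint_{Q_r}|\nabla v|\Big).
\]
For small $r$ we absorb the oscillation from the right-hand side, so that
the bound becomes $Cr^{\beta/2}(1+|(\nabla v)_{Q_r}|)$. In particular,
\[
 |(\nabla v)_{Q_{r/2}}-(\nabla v)_{Q_r}|
 \le Cr^{\beta/2}\big(1+|(\nabla v)_{Q_r}|\big).
\]
Along dyadic radii the means are therefore bounded and converge to a
matrix $P$. It follows that $\fint_{Q_r}|\nabla v-P|\to0$ as $r\to0$. By
\eqref{eq:time}, $P_r(t)\to P$ uniformly for $|t|<r^2$. Consequently
\[
 A_r(t):=\int Du(t)\,\zeta_r\,dx\to A_0:=P^{\rm sym}-\nabla a(0)
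\]
uniformly for $|t|<r^2$.

Define $\tilde A(t)$ by $V(\tilde A(t))=(V(Du))_{B_r}(t)$. By
Lemma~\ref{lem:hammer}, $|V(B)-V(\tilde A)|^2$ is comparable to
$\varphi_{\mu+|\tilde A|}(|B-\tilde A|)$, which is convex in $B$. The
inequalities of Jensen and Poincar\'e give
\[
 |V(A_r(t))-V(\tilde A(t))|^2
 \le c\fint_{B_r}|V(Du)-V(\tilde A(t))|^2
 \le cr^2\fint_{B_r}|\nabla V|^2.
\]
We average in time and use \eqref{eq:good} and $A_r(t)\to A_0$. This
yields $\fint_{Q_r}|V(Du)-V(A_0)|^2\to0$, and hence
$\fint_{Q_r}|Dv-P^{\rm sym}|^p\to0$. Finally, Korn's inequality gives
\[
 \fint_{B_r}|\nabla v-P_r(t)|^p\le c\fint_{B_r}|Dv-P^{\rm sym}|^p.
\]
Since $P_r(t)\to P$ uniformly, \eqref{eq:crit} follows.
\end{proof}

\end{document}
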